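\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{proposition*}{Proposition}

\newcommand\ex{\ensuremath{\mathrm{ex}}}
\newcommand\dist{\ensuremath{\mathrm{dist}}}
\newcommand\cH{{\mathcal H}}
\newcommand\cQ{{\mathcal Q}}

\title{On degree powers and a bipartite graph without Tur\'an asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H os and Simonovits conjectured that the Tur\'an number of every bipartite graph is asymptotic to $cn^\alpha$ for some constants $c$ and $\alpha$. We disprove this with an explicit subdivision $J$ of $K_{3,3}$ on 16 vertices. We show that $\ex(n,J)/n^{4/3}$ has upper limit $1/2$, and that it approaches this value only when $n$ is asymptotically a power of 8.

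The same oscillation occurs for the largest sum of $r$th powers of the degrees of a $J$-free graph, for every $0<r<3/2$. We also obtain a 3-chromatic graph for which the second term of the degree power problem oscillates for every positive integer $r$.
\end{abstract}

\section{Introduction}

For a graph $G$ and a real number $r>0$, write $e_r(G)=\sum_{v}d(v)^r$, and let $\ex_r(n,F)$ be the maximum of $e_r(G)$ over the $F$-free graphs on $n$ vertices. This function was introduced by Caro and Yuster \cite{cy}. For $r=1$ it is twice the Tur\'an number $\ex(n,F)$. Gerbner \cite{ger} studied it for integer $r$ through its connection with counting stars.

Let $F$ be bipartite. For large $r$ the asymptotics of $\ex_r(n,F)$ is known. Sharpening a result of F\"uredi and K\"undgen \cite{fk}, Gao, Liu, Ma and Pikhurko \cite{glmp} proved that if $\ex(n,F)=O(n^{2-1/p})$ and $r>p\ge 1$, then $\ex_r(n,F)=(\tau-1+o(1))n^r$, where $\tau$ is the least order of a color class of $F$. For small $r$ it has not been known whether an asymptotic formula exists at all. The case $r=1$ is a basic conjecture of extremal graph theory, due to Erd\H os and Simonovits (see \cite[Conjecture 1.6]{fs} and \cite{gp}). It asserts that for every bipartite graph $F$ with at least two edges there are $c>0$ and a rational $\alpha$ such that
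\begin{equation}\label{conj}
\ex(n,F)=(c+o(1))n^\alpha .
\end{equation}
The existence of $c$ and $\alpha$, and the rationality of $\alpha$, are the two parts of Erd\H os problem 713. Both are reported as open in \cite{ab}. The converse conjecture, that every rational $\alpha\in[1,2)$ is the exponent of some bipartite graph, was proved recently \cite{ab,cjj}, after Bukh and Conlon \cite{bc} had settled it for finite families. The analogous statement is false when triangles are counted instead of edges, see \cite{gp}. Even for the hexagon it is not known whether \eqref{conj} holds, see \cite{fnv}.

We show that \eqref{conj} can fail. Take $K_{3,3}$ with parts $\{a,b,c\}$ and $\{x,y,z\}$. Replace each of the six edges at $a$ or $b$ by a path of length 2, replace $cy$ and $cz$ by paths of length 3, and keep the edge $cx$. Let $J$ denote the resulting graph. It has 16 vertices and 19 edges, and it is bipartite with color classes of order 7 and 9.

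\begin{thm}\label{main}
We have
\[0<\liminf_{n\to\infty}\frac{\ex(n,J)}{n^{4/3}}<\limsup_{n\to\infty}\frac{\ex(n,J)}{n^{4/3}}=\frac12.\]
In particular, there are no real numbers $c>0$ and $\alpha$ with $\ex(n,J)=(c+o(1))n^\alpha$.
\end{thm}

As $\ex(n,J)$ is increasing in $n$, this follows from the case $r=1$ of the next theorem.

\begin{thm}\label{powers}
Let $0<r<3/2$.

\textbf{(i)} We have $\ex_r(n,J)\le(1+o(1))n^{1+r/3}$.

\textbf{(ii)} If $n=8^k$ with $k$ odd, then $\ex_r(n,J)=(1+o(1))n^{1+r/3}$.

\textbf{(iii)} For every $\varepsilon>0$ there is a $\delta>0$ such that if $n$ is sufficiently large and $\log_8n$ has distance at least $\varepsilon$ from every integer, then $\ex_r(n,J)\le(1-\delta)n^{1+r/3}$.
\end{thm}

The bound $3/2$ cannot be increased, since the result of \cite{glmp} quoted above gives $\ex_r(n,J)=(6+o(1))n^r$ for $r>3/2$. Note also that $\ex(n,J)=\Theta(n^{4/3})$. Thus we do not decide whether every bipartite graph has a Tur\'an number of order $n^\alpha$, or whether such an $\alpha$ must be rational.

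Let us turn to non-bipartite graphs $F$. The decomposition family of $F$ consists of the graphs spanned by two classes of a proper $\chi(F)$-coloring, and $\mathrm{biex}(n,F)$ is the Tur\'an number of this family. Gerbner \cite{ger} proved that $\ex_r(n,F)=e_r(T)+\Theta(\mathrm{biex}(n,F)n^{r-1})$ for a complete $(\chi(F)-1)$-partite graph $T$. We show that the second term here need not be asymptotic to a constant times a power of $n$. Let $J^+$ be obtained from $J$ by adding two non-adjacent vertices, each joined to every vertex of $J$.

\begin{corollary}\label{nondeg}
For every positive integer $r$, the sequence $(\ex_r(n,J^+)-\ex_r(n,K_3))/n^{r+1/3}$ has distinct, positive and finite lower and upper limits.
\end{corollary}

The first of our two main steps shows that $J$-free graphs behave like graphs without $C_4$ and $C_6$, although $J$ has girth 8. A pair of distinct vertices is \textit{thick} if it has at least 16 common neighbors. A path or cycle is \textit{thin} if no two vertices at distance two along it form a thick pair. A walk of length 3 is \textit{unique} if it is the only thin path of length 3 between its ends.

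\begin{proposition}\label{uniq}
Let $G$ be an $n$-vertex $J$-free graph with maximum degree at most $d$, where $d\ge n^{1/3}$. Then all but $o(nd^3)$ walks of length 3 in $G$ are unique.
\end{proposition}

A nearly extremal graph is therefore an approximate generalized quadrangle. In the second step we use $J$ again, to build from it an elementary abelian 2-group of order $(1+o(1))n^{1/3}$.

Several ingredients come from earlier work. The construction in \textbf{(ii)} is the polarity graph of the symplectic quadrangle, used for the hexagon by Lazebnik, Ustimenko and Woldar \cite{luw}. The graph $J$ expresses the failure of regularity in a generalized quadrangle, and it is classical that both the points and the lines of the symplectic quadrangle are regular exactly in characteristic 2, see \cite{pt}. Symplectic quadrangles, their characteristic, and subdivisions of $K_{3,3}$ were also used in the counterexample to the compactness conjecture in \cite{oai}. In Section \ref{two} we use heavy and light paths in the spirit of \cite{cjl}, and count cycles in the spirit of \cite{jan}. Lemma \ref{group} is an approximate version of a characterization of elementary abelian 2-groups among Latin squares \cite{hw}, proved by an argument similar to self-correction \cite{blr}.

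Section \ref{two} contains the proof of Proposition \ref{uniq}. We prove \textbf{(i)} and \textbf{(ii)} of Theorem \ref{powers} in Section \ref{three}, \textbf{(iii)} in Section \ref{four}, and Corollary \ref{nondeg} in Section \ref{five}.

\section{Counting paths of length three}\label{two}

Walks, paths and cycles are sequences of vertices, so they have a starting point and a direction. An $\ell$-walk has $\ell$ edges. Asymptotic notation refers to a sequence of graphs with $n\to\infty$, and in indirect arguments we pass to subsequences without comment. We write w.h.p.\ for ``with probability $1-o(1)$''. In this section $G$ and $d$ are as in Proposition \ref{uniq}.

\begin{lemma}\label{thick}
Let $X$ and $X'$ be independent, identically distributed neighbors of a vertex $v$, taking each value with probability at most $\delta$. Then the probability that they are equal or form a thick pair is at most $(21\delta)^{1/12}$.
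\end{lemma}

\begin{proof}
Let $p$ be this probability, and take seven independent samples $x,y,z,a,b,m,m'$. By two applications of Jensen's inequality, with probability at least $p^{12}$ each pair in $\{x,y,z\}\times\{a,b,m,m'\}$ is equal or thick. In that case the samples cannot be distinct. Otherwise we could greedily choose new common neighbors for the pairs in $\{x,y,z\}\times\{a,b\}$ and for $(m,y)$ and $(m',z)$, and obtain $J$ with $c=v$. Hence $p^{12}\le\binom72\delta$.
\end{proof}

In particular, at most $2d^{23/12}$ of the 2-walks with a given middle vertex are not thin paths. Also, $O(nd^{\ell-1})$ of the $\ell$-walks repeat a vertex. Therefore, for fixed $\ell$,
\begin{equation}\label{thin}
\text{all but $o(nd^\ell)$ of the $\ell$-walks are thin paths.}
\end{equation}

Let $w_\ell(u,v)$ be the number of thin $\ell$-paths from $u$ to $v$. A vertex occupies a given inner position in at most 15 thin 3-paths from $u$ to $v$, so $w_3(u,v)\le15d$. We call $(u,v)$ \textit{heavy} if $w_3(u,v)\ge K$, where $K$ is a large absolute constant. A heavy pair is joined by a 3-path whose inner vertices avoid any 16 prescribed vertices. Moreover, Lemma \ref{thick}, applied at $u$ and at $v$, shows that at least half of the $w_3(u,v)^2$ ordered pairs of thin 3-paths joining a heavy pair form a thin 6-cycle.

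\begin{lemma}\label{hexa}
We have $\sum_{u,v}w_3(u,v)^2=O(nd^{10/3})$.
\end{lemma}

\begin{proof}
Fix a vertex $y$ and a set $\cH$ of thin 6-cycles $ypmsxp'$ with $(y,s)$ heavy. Let $h(x)$ be the number of vertices $s$ such that some member of $\cH$ has fourth vertex $s$ and fifth vertex $x$. An ordered pair of members $ypmsxp'$ and $ypmtzp''$ is \textit{proper} if $xsmtz$ is a thin path. In a proper pair the vertices $y,p,m,s,x,t,z$ are distinct.

Suppose that $N$ members begin with $ypm$. At most $15d$ of them have a given fourth vertex, and at most $15^2$ have a given fifth vertex. If $N\ge Cd$ for a large constant $C$, then by Lemma \ref{thick} at $m$, at least $N^2/2$ pairs of them are proper. There are at most $d^2$ choices for $(p,m)$. By convexity, either $|\cH|\le2Cd^3$, or there are at least $|\cH|^2/(8d^2)$ proper pairs.

Now fix $x$ and $z$; there are at most $d^2$ choices for each. No three proper pairs with these $x$ and $z$ have pairwise disjoint sets $\{p,m,s,t\}$. Indeed, the vertices $m$ of two of them could serve as $a$ and $b$ in a copy of $J$. The third would give $c=s$, the edge $cx$ and the path $cmtz$, and we could complete $J$ because $(c,y)$ is heavy. Hence a set $Z$ of at most 8 vertices meets all the sets $\{p,m,s,t\}$.

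A given $m$ belongs to at most $15^5$ of these proper pairs, so it is enough to count the choices of $m$. If $s\in Z$ is given, then $m$ is the third vertex of a thin 3-path from $y$ to $s$. It is also a common neighbor of $s$ and one of at most $h(z)$ vertices $t$. The case $t\in Z$ is symmetric. If $p\in Z$ is given, then $m$ is the second vertex of a thin 3-path from $p$ to $x$. It is also a common neighbor of $p$ and one of at most $h(x)$ vertices $s$. The pairs $(s,t)$ and $(p,s)$ are not thick. So the number of proper pairs with given $x$ and $z$ is $O(h(x)+h(z))$. It is also $O(k)$ if every member of $\cH$ satisfies $w_3(y,s)\le k$ and $w_3(p,x)\le k$.

We apply this twice, with $k=d^{2/3}$. First let $\cH$ consist of all the thin 6-cycles starting at $y$ with $w_3(y,s)>k$. Summing over such $s$, we have
\[|\cH|\ge\frac12\sum_s w_3(y,s)^2\ge\frac k2\sum_s w_3(y,s)\ge\frac k2\sum_x h(x).\]
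Thus there are $O(d^2|\cH|/k)$ proper pairs, and $|\cH|=O(d^3+d^4/k)=O(d^{10/3})$. Next let $\cH$ consist of those with $K\le w_3(y,s)\le k$ and $w_3(p,x)\le k$. There are $O(d^4k)$ proper pairs, and $|\cH|=O(d^3\sqrt k)=O(d^{10/3})$.

A thin 6-cycle with $(y,s)$ heavy is of one of these two kinds, or becomes one of the first kind when started at $p$. So the heavy pairs contribute $O(nd^{10/3})$ to the sum in the lemma. The other pairs contribute at most $Knd^3$.
\end{proof}

Let $S=\sum_{u,v}w_4(u,v)^2$. A thin 8-cycle is \textit{light} if none of its eight 3-subpaths has heavy ends.

\begin{lemma}\label{octa}
Assume that $S=\Omega(nd^5)$. Choose uniformly one of the $S$ ordered pairs of thin 4-paths with the same first vertex $u$ and the same last vertex $v$. Then w.h.p.\ $w_4(u,v)\ge d^{3/5}$ and the two paths form a light 8-cycle.
\end{lemma}

\begin{proof}
Let $\Lambda=d^{3/5}$. Call a thin path $v_0\dots v_4$ \textit{spread} if both $w_3(v_0,v_3)$ and $w_3(v_1,v_4)$ are at most $w_4(v_0,v_4)/\Lambda$. By Lemma \ref{hexa}, the probability that the first path is not spread is at most
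\[\frac{\Lambda}{S}\sum_{v_0\dots v_4\text{ thin}}\bigl(w_3(v_0,v_3)+w_3(v_1,v_4)\bigr)\le\frac{2\Lambda d}{S}\sum_{u,v}w_3(u,v)^2=O(d^{-1/15}).\]
Hence w.h.p.\ both paths are spread, at least half of the thin 4-paths from $u$ to $v$ are spread, and $w_4(u,v)\ge\Lambda$. Observe that each vertex is an inner vertex of $O(w_4(u,v)/\Lambda)$ spread paths from $u$ to $v$. Together with Lemma \ref{thick} at $u$ and at $v$, this shows that w.h.p.\ the two paths form a thin 8-cycle $v_0\dots v_7$. So there are $(1-o(1))S$ thin 8-cycles, and up to an error of $o(1)$ our cycle is uniformly distributed among them. This distribution is invariant under rotation.

It remains to exclude that $(v_1,v_4)$ is heavy with probability at least some fixed $\varepsilon>0$. Call $(x,y)$ \textit{rich} if $(c,y)$ is heavy for at least $\varepsilon\Lambda/4$ neighbors $c$ of $x$. If $(x,y)$ is not rich, then at most $\varepsilon w_4(x,y)/4$ spread paths from $x$ to $y$ have such a $c$ as their second vertex. Thus $(v_0,v_4)$ is rich with probability at least $3\varepsilon/4-o(1)$. So in at least $\varepsilon S/2$ thin 8-cycles, $(v_0,v_4)$ is rich and $v_2\dots v_6$ is spread.

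Note that $S$ is the sum of $w_4(a,b)$ over all the thin paths $auxu'b$. Therefore, one such path is completed to a cycle by at least $\varepsilon w_4(a,b)/2$ spread paths whose middle vertex $y$ makes $(x,y)$ rich. By averaging, there is a vertex $c\in N(x)\setminus\{a,u,u',b\}$ such that $(c,y)$ is heavy for $\Omega(w_4(a,b)\Lambda/d)$ of these paths. Each vertex is an inner vertex of $O(w_4(a,b)/\Lambda)$ of them, and $\Lambda^2/d\to\infty$. Hence two of them are internally disjoint and avoid $c$. Joining their middle vertices to $c$ by 3-paths, we obtain $J$, a contradiction.
\end{proof}

We can now prove Proposition \ref{uniq}. Let us recall its statement.

\begin{proposition*}
All but $o(nd^3)$ walks of length 3 in $G$ are unique.
\end{proposition*}

\begin{proof}
Assume not. Two 3-paths with the same ends differ in the second or in the third vertex. Using \eqref{thin} and reversing paths if necessary, we find $\Omega(nd^3)$ thin paths $cmsy$, for each of which we can fix a thin path $cm's'y$ with $m'\ne m$. If $t(c)$ of them start at $c$, then $d(c)\ge t(c)/d^2$. So they extend to at least $\sum_c t(c)^2/d^2=\Omega(nd^4)$ walks $xcmsy$. Let $\cQ$ be the set of those walks that are thin paths, so that $|\cQ|=\Omega(nd^4)$. We call $xcm's'y$ the \textit{partner} of $xcmsy$.

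By the Cauchy--Schwarz inequality, any $\Omega(nd^4)$ thin 4-paths contain $\Omega(d^8)=\Omega(nd^5)$ pairs with the same ends. Thus Lemma \ref{octa} applies. There are at most $Knd^5$ light 8-cycles, so $S=\Theta(nd^5)$. Consequently, any set of $\Omega(nd^4)$ thin 4-paths contains the first random path of Lemma \ref{octa} with probability $\Omega(1)$. It follows that $(c,y)$ is heavy for only $o(nd^4)$ members of $\cQ$, and we discard them. Now every walk is the partner of fewer than $K$ members. By \eqref{thin} we may also discard the members whose partner is not a thin path.

Choose $(x,y)$ with probability $w_4(x,y)^2/S$, and then choose thin 4-paths
\[P_1=xu_1as_1y,\qquad P_2=xu_2bs_2y,\qquad P_3=xcmsy\]
uniformly and independently. Any two of them are distributed as in Lemma \ref{octa}. With probability $\Omega(1)$ we have $P_3\in\cQ$, and then we let $P_3'=xcm's'y$ be its partner. For $i\le2$, the pair $(P_i,P_3')$ takes any value with at most $K$ times the probability that $(P_i,P_3)$ does. So with probability $\Omega(1)$ all of the following hold: $P_3\in\cQ$, $w_4(x,y)\ge d^{3/5}$, and each of the five pairs $(P_1,P_2)$, $(P_i,P_3)$, $(P_i,P_3')$ forms a light 8-cycle.

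Each such triple has probability $1/(Sw_4(x,y))$, so there are $\Omega(nd^5\cdot d^{3/5})$ of them. Hence $\Omega(d^{3/5})$ of them share the vertices $x,u_1,a,u_2,b,c$, and we consider only these. A given $y$ occurs in at most $15^2K$ of them. A given $s_1$ allows fewer than $K$ choices of $y$, since $s_1ys_2b$ is a subpath of a light cycle. The same holds for $s_2$, $s$ and $s'$, using the paths through $y$ and $s_1$ to $a$. Thus every vertex lies in the set $A=\{y,s_1,s_2,s,s'\}$ for $O(1)$ triples.

Therefore, there are two triples such that the set $A$ of each is disjoint from the set $A\cup\{m,m'\}$ of the other. Take $P_1$ and $P_2$ from both triples and $P_3$ from the first. From the second take $P_3$ or $P_3'$, whichever avoids the vertex $m$ of the first. These six paths form $J$, a contradiction.
\end{proof}

\section{The connection between degree powers and counting paths}\label{three}

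We start with the construction.

\begin{proof}[Proof of \textbf{(ii)} of Theorem \ref{powers}, assuming \textbf{(i)}]
Let $q=2^k$ with $k$ odd. Take the $q^3+q^2+q+1$ points of the projective space of $\mathbb F_q^4$, and the lines that are totally isotropic for a non-degenerate alternating form. By a theorem of Tits \cite{tits} (see also \cite{luw}), there is a bijection $\theta$ from the points to these lines such that $u\in\theta(v)$ if and only if $v\in\theta(u)$. Join distinct points $u$ and $v$ if $u\in\theta(v)$. This graph is $C_4$-free, all its degrees are $q$ or $q+1$, and two points with a common neighbor are orthogonal.

Suppose that it contains $J$, with paths $cmsy$ and $cm's'z$. The points $x,y,z$ lie on the line $a^\perp\cap b^\perp$. As $m$ is orthogonal to $x$ and $y$, it is orthogonal to $z$. So is $m'$, and $m,m'$ span $\theta(c)$. Hence $z\in\theta(c)^\perp=\theta(c)$, and $cm's'z$ is a 4-cycle, a contradiction.

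Deleting $q^2+q+1$ vertices removes $O(q^3)$ edges. We obtain a $J$-free graph on $8^k$ vertices in which almost all degrees are $(1+o(1))q$.
\end{proof}

In the rest of this section we write $q=n^{1/3}$.

\begin{lemma}\label{square}
If $G$ is an $n$-vertex $J$-free graph with maximum degree at most $d$, where $d\ge q$, then $\sqrt{e_2(G)/n}\le q+o(d)$.
\end{lemma}

\begin{proof}
Let $\sigma=\sqrt{e_2(G)/n}$. The number of 4-walks is $\sum_v(\sum_{u\in N(v)}d(u))^2\ge n\sigma^4$. A 4-walk is an edge followed by a 3-walk, and at most $n$ unique 3-walks start at any vertex. By Proposition \ref{uniq}, there are at most $ne_1(G)+o(nd^4)\le n^2\sigma+o(nd^4)$ walks of length 4. Hence $\sigma(\sigma^3-q^3)\le o(d^4)$. If $\sigma>q$, the left-hand side is at least $(\sigma-q)^4$.
\end{proof}

We handle large degrees as in \cite{fk}. Suppose that for each $m$, every $m$-vertex subgraph of $G$ has at most $\kappa m^{4/3}$ edges, and let $d_1\ge\dots\ge d_n$ be the degrees. Partition $V(G)$ into at most $2n/s$ sets of order at most $s$, and add the $s$ vertices of largest degree to each set. This gives
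\begin{equation}\label{top}
sd_s\le d_1+\dots+d_s\le2\cdot\frac{2n}{s}\cdot\kappa(2s)^{4/3}\le11\kappa ns^{1/3}.
\end{equation}

\begin{lemma}\label{trunc}
We have $\ex(n,J)=O(n^{4/3})$. If $1\le r<3/2$, then every $n$-vertex $J$-free graph $G$ has a spanning subgraph $G'$ with $e_r(G')=e_r(G)-o(nq^r)$ and $e_2(G')\le(1+o(1))nq^2$.
\end{lemma}

\begin{proof}
If $\kappa=\ex(n,J)/n^{4/3}$ is unbounded, consider those $n$ for which it is larger than ever before. In an extremal graph, delete the edges at the $\lceil10^{-5}n\rceil$ vertices of largest degree. By \eqref{top}, the remaining graph has average degree at least $\kappa q$ and maximum degree $O(\kappa q)$. This contradicts Lemma \ref{square}.

So \eqref{top} holds in every $J$-free graph with an absolute constant $\kappa$. Fix $p$ with $r<p<3/2$. As $d_s=O(ns^{-2/3})$, we have $e_p(G)=O(nq^p)$. For a fixed $\varepsilon>0$, obtain $G'$ by deleting the edges at the $\lceil\varepsilon^3n\rceil$ vertices of largest degree. We delete $O(\varepsilon nq)$ edges and the maximum degree becomes $O(q/\varepsilon^2)$. Thus $e_2(G')\le(1+o(1))nq^2$ by Lemma \ref{square}. Treating the degrees below and above $q/\varepsilon$ separately, we get
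\[e_r(G)-e_r(G')\le r(q/\varepsilon)^{r-1}O(\varepsilon nq)+(q/\varepsilon)^{r-p}e_p(G)=O(\varepsilon^{2-r}+\varepsilon^{p-r})nq^r.\]
It remains to let $\varepsilon$ tend to 0 sufficiently slowly.
\end{proof}

\begin{proof}[Proof of \textbf{(i)} of Theorem \ref{powers}]
For $r\ge1$, apply Lemma \ref{trunc} and the power mean inequality $e_r(G')\le n(e_2(G')/n)^{r/2}$. For $r<1$, use $e_r(G)\le n(e_1(G)/n)^r$.
\end{proof}

\begin{lemma}\label{regul}
Let $0<r<3/2$ and let $G$ be an $n$-vertex $J$-free graph with $e_r(G)\ge(1-o(1))nq^r$. Then $G$ has a spanning subgraph with maximum degree at most $\lceil q\rceil$ and $(1-o(1))nq/2$ edges.
\end{lemma}

\begin{proof}
By the power mean inequality we may assume that $r\ge1$. Take $G'$ from Lemma \ref{trunc} and let $t_v=d_{G'}(v)/q$. The function $\varphi(t)=1+\frac r2(t^2-1)-t^r$ is non-negative for $t\ge0$, vanishes only at $t=1$, and grows quadratically. The average of $\varphi(t_v)$ is $o(1)$, hence so is the average of $|t_v-1|$. Therefore, $G'$ has $(1+o(1))nq/2$ edges, and deleting $o(nq)$ of them makes every degree at most $\lceil q\rceil$.
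\end{proof}

\section{Nearly extremal graphs}\label{four}

By Lemma \ref{regul}, \textbf{(iii)} of Theorem \ref{powers} follows from the next statement, which we prove in this section.

\begin{thm}\label{stab}
Let $d=\lceil n^{1/3}\rceil$. Suppose that for an infinite sequence of values of $n$ there is an $n$-vertex $J$-free graph $G$ with maximum degree at most $d$ and $(1-o(1))nd/2$ edges. Then along this sequence $d=(1+o(1))2^k$ for some integers $k=k(n)$.
\end{thm}

Until the end of the proof of Lemma \ref{latin}, statements about distributions, including uniformity and independence, are meant up to an error of $o(1)$ in total variation. In particular, a random object only needs to be defined w.h.p.

We have $\sum_v(d-d(v))=o(nd)$. By induction on $t$, a fixed tree with $t$ edges has $(1-o(1))nd^t$ homomorphisms to $G$. So we obtain a uniform homomorphism by mapping any one vertex uniformly, and then repeatedly moving to random neighbors. By Proposition \ref{uniq} there are $(1-o(1))nd^3=(1-o(1))n^2$ unique 3-paths. Thus almost every pair $(c,y)$ is joined by one, and we denote its second vertex by $p(c,y)$. Two vertices are \textit{far} if their distance is at least 3. A uniform pair is w.h.p.\ far.

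A \textit{link} from $u$ to $v$ is a walk $ugmhv$ in which both 3-subwalks are unique. It is determined by $(u,g,v)$, and also by $(u,h,v)$. Hence $\pi_{uv}(g)=h$ defines a partial bijection from $N(u)$ to $N(v)$, with inverse $\pi_{vu}$. There are $(1-o(1))n^2d$ links, so almost every pair is joined by $(1-o(1))d$ links. Thus a uniform 4-walk is the same as a random link between a uniform pair, and this link can be specified by a random neighbor of either end.

An \textit{octagon} is a closed 8-walk in which all eight 3-subwalks are unique.

\begin{lemma}\label{rotate}
Two independent random links between a uniform pair form a uniform octagon. Conversely, any two opposite vertices of a uniform octagon form a uniform pair, joined by two independent random links. Every 5-subwalk of a uniform octagon is uniform, and w.h.p.\ its eight vertices are distinct.
\end{lemma}

\begin{proof}
Let the links be $ugmhv$ and $ug'm'h'v$. The walk $g'ugmhv$ is uniform. So are the three walks obtained from it by exchanging the roles of the two links or of the two ends. These four walks contain all eight 3-subwalks, so w.h.p.\ we get an octagon. An octagon is determined by any 5-subwalk. Hence there are $(1-o(1))nd^5$ octagons and ours is uniform. The rest follows because the set of octagons is invariant under rotation, and a uniform 5-walk is w.h.p.\ a path.
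\end{proof}

We use that $G$ is $J$-free in the next two lemmas.

\begin{lemma}\label{func}
There is a function $f$ with the following property. If $(x,y)$ is a uniform pair and $c_1,c_2,c_3$ are independent random neighbors of $x$, then w.h.p.
\[p(c_3,y)=f\bigl(x,c_1,c_2,c_3,p(c_1,y),p(c_2,y)\bigr).\]
\end{lemma}

\begin{proof}
Let $a=p(c_1,y)$, $b=p(c_2,y)$ and $c=c_3$. By Lemma \ref{rotate}, we may instead first choose a uniform pair $(a,b)$, then two independent links between them with middle vertices $x$ and $y$, and then $c\in N(x)$. Add a third independent link from $a$ to $b$, with middle vertex $z$. Let $cmsy$ and $cm's'z$ be the unique 3-paths from $c$ to $y$ and $z$. Given $(x,c_1,c_2,c,a,b)$, the vertices $m$ and $m'$ are independent and identically distributed. So it is enough to show that w.h.p.\ $m=m'$, for then $f$ can be their most likely value.

We have built a homomorphic image of $J$. Any two of the three links from $a$ to $b$ form a uniform octagon. The same holds for the three links from $x$ to $y$ through $a,b,m$, and for the three links from $x$ to $z$ through $a,b,m'$. Thus w.h.p.\ the only possible coincidences other than $m=m'$ put $m$ or $s$ in $N(z)\cup\{z\}$, or put $m'$ or $s'$ in $N(y)\cup\{y\}$. These do not occur w.h.p., since $(y,z)$, $(c,y)$ and $(c,z)$ are uniform pairs and hence far. As $G$ is $J$-free, w.h.p.\ $m=m'$.
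\end{proof}

A \textit{random spider} consists of three independent random 2-walks $tiu$, $tjv$ and $txw$ from a uniform vertex $t$. Its \textit{leaves} are $u,v,w$. Let $g_0$ be a random neighbor of $u$, and let
\[g_1=\pi_{uv}(g_0),\quad g_2=\pi_{vw}(g_1),\quad g_3=\pi_{wu}(g_2),\quad g_4=\pi_{uv}(g_3),\quad g_5=\pi_{vw}(g_4),\quad g_6=\pi_{wu}(g_5).\]
Any two leaves form a uniform pair, so w.h.p.\ each of the three maps is defined on $(1-o(1))d$ vertices. Therefore, given the spider, each $g_\ell$ is a random neighbor of the corresponding leaf.

\begin{lemma}\label{invol}
We have $g_6=g_0$ w.h.p.
\end{lemma}

\begin{proof}
Let $m_\ell$ be the middle vertex of the link that takes $g_{\ell-1}$ to $g_\ell$. We claim that w.h.p.\ the leaves are pairwise far, and

\textbf{(a)} each $g_\ell$ is far from the two leaves other than its own;

\textbf{(b)} each $m_\ell$ is far from the leaf that is not an end of its link;

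\textbf{(c)} $g_{\ell-1}$ and $g_{\ell+1}$ are far for $1\le \ell\le5$.

Two leaves form a uniform pair, and so do the pairs in \textbf{(a)}. By symmetry, it is enough to prove \textbf{(b)} and \textbf{(c)} for $\ell=1$. The links $uitjv$ and $ug_0m_1g_1v$ form a uniform octagon, so $(m_1,t)$ is a uniform pair. Then so is $(m_1,w)$, proving \textbf{(b)}. For \textbf{(c)}, condition on the walk $tjvg_1$. The pair $(m_1,g_0)$ is now determined by $(i,u)$, and $(m_2,g_2)$ by $(x,w)$, so these two pairs are independent. Each of them extends $tjvg_1$ to a 5-subwalk of a uniform octagon. Hence they are independent random 2-walks from $g_1$. So $g_0m_1g_1m_2g_2$ is a uniform 4-walk, and its ends form a uniform pair.

By \textbf{(a)} and \textbf{(b)}, the set of leaves within distance 2 distinguishes the groups
\[\{u,g_0,g_3,g_6\},\ \{v,g_1,g_4\},\ \{w,g_2,g_5\},\ \{m_1,m_4\},\ \{m_2,m_5\},\ \{m_3,m_6\}\]
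from each other. By \textbf{(c)}, we have $g_\ell\ne g_{\ell+3}$ and $m_\ell\ne m_{\ell+3}$, as otherwise $g_\ell$ and $g_{\ell+2}$ would have a common neighbor. So if $g_6\ne g_0$, then these 16 vertices are distinct. They form $J$, with $g_2,g_4,u$ in the roles of $a,b,c$ and $g_3,g_1,g_5$ in the roles of $x,y,z$.
\end{proof}

Next we find a partial Latin square in which almost any two cells of a column lie in a $2\times2$ subsquare. We state this in terms of its rows.

\begin{lemma}\label{latin}
There are permutations $\rho_1,\dots,\rho_d$ of $[d]$ such that

\textbf{(i)} all but $o(d^2)$ pairs in $[d]^2$ have the form $(s,\rho_i(s))$;

\textbf{(ii)} $\rho_j^{-1}\rho_i(s)=\rho_i^{-1}\rho_j(s)$ for all but $o(d^3)$ triples $(i,j,s)$.
\end{lemma}

\begin{proof}
Consider a star $\sigma=(x;c_1,c_2,c_3)$ with center $x$. Let $R_\sigma$ be the set of triples in $N(c_1)\times N(c_2)\times N(c_3)$ in which each coordinate is obtained from the other two by the function $f$, with the leaves permuted accordingly. Any two coordinates of a member of $R_\sigma$ determine the third. By Lemma \ref{func}, if $\sigma$ and $y$ are uniform and independent, then w.h.p.
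\begin{equation}\label{inR}
\bigl(p(c_1,y),p(c_2,y),p(c_3,y)\bigr)\in R_\sigma.
\end{equation}

Take a random spider, and let $c=f(t,i,j,x,u,v)$ and $\sigma=(x;t,c,w)$. Note that $\sigma$ depends only on the spider. Let $ugmhv$ be a random link. By Lemma \ref{rotate}, $(t,m)$ is a uniform pair and $i,j,x$ are independent random neighbors of $t$, with $p(i,m)=u$ and $p(j,m)=v$. By Lemma \ref{func}, w.h.p.\ the unique 3-path from $x$ to $m$ has the form $xcsm$. So
\[tiugm,\qquad tjvhm,\qquad txcsm\]
are independent random links between a uniform pair, and $w$ is an independent random neighbor of $x$. In particular, the tree formed by $\sigma$ and the edges $ti,tj,cs$ is uniform.

The first and the third of these links form a uniform octagon, in which $x$ is opposite to $g$. Hence $\sigma$ and $g$ are uniform and independent. Moreover, $p(t,g)=i$, $p(c,g)=s$ and $p(w,g)=\pi_{uw}(g)$. The same argument applies to $h$. Thus \eqref{inR} shows that w.h.p.\ both $(i,s,\pi_{uw}(g))$ and $(j,s,\pi_{vw}(h))$ are in $R_\sigma$.

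Apply this to $(g,h)=(g_0,g_1)$ and to $(g,h)=(g_3,g_4)$, writing $s'$ instead of $s$ in the second case. By Lemma \ref{invol}, w.h.p.\ $\pi_{uw}(g_0)=g_5$. So w.h.p.\ $R_\sigma$ contains
\[(i,s,g_5),\quad(j,s,g_2),\quad(i,s',g_2),\quad(j,s',g_5).\]
Fix a $\sigma$ for which $(1-o(1))d^3$ triples $(i,j,s)$ extend to such a pattern. Then $|R_\sigma|=(1-o(1))d^2$. Identify each of the three neighborhoods with a subset of $[d]$. For each $i\in[d]$, extend the partial bijection $\{(s,g):(i,s,g)\in R_\sigma\}$ to a permutation $\rho_i$. Now \textbf{(i)} holds because $(s,g)$ determines $i$, and the pattern gives $\rho_j^{-1}\rho_i(s)=s'=\rho_i^{-1}\rho_j(s)$.
\end{proof}

The next lemma completes the proof of Theorem \ref{stab}.

\begin{lemma}\label{group}
If there are permutations as in Lemma \ref{latin}, then $d=(1+o(1))2^k$ for an integer $k$.
\end{lemma}

\begin{proof}
Let $\dist(\alpha,\beta)$ be the proportion of points at which the permutations $\alpha$ and $\beta$ differ. This metric is invariant under multiplication on either side. Choose $j$ such that \textbf{(ii)} fails for $o(d^2)$ pairs $(i,s)$, and multiply every $\rho_i$ on the left by $\rho_j^{-1}$. Both assumptions still hold, and now the average of $\dist(\rho_i,\rho_i^{-1})$ is $o(1)$. By \textbf{(ii)}, the average of $\dist(\rho_i\rho_j,\rho_j\rho_i)$ is also $o(1)$.

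Let $D(\alpha)$ be the average of $\dist(\alpha\rho_j,\rho_j\alpha)$ over $j$. Then $D(\alpha\beta)\le D(\alpha)+D(\beta)$ and $D(\alpha^{-1})=D(\alpha)$. For some positive $\eta=o(1)$, all but $o(d)$ indices $i$ satisfy $D(\rho_i)\le\eta$ and $\dist(\rho_i,\rho_i^{-1})\le\eta$. Let $A$ be the set of these $\rho_i$, and let $W$ be the set of products of at most five members of $A$.

Let $\alpha,\beta\in W$, $\gamma=\alpha^{-1}\beta$ and $\delta=\dist(\alpha,\beta)$. If $\gamma$ fixes $s$ but not $\rho_j(s)$, then $\gamma\rho_j(s)\ne\rho_j\gamma(s)$. So \textbf{(i)} gives $\delta(1-\delta)\le D(\gamma)+o(1)=o(1)$. Thus every distance in $W$ is $o(1)$ or $1-o(1)$, with a uniform error term. Write $\alpha\sim\beta$ in the first case. This is an equivalence relation on $W$.

The members of $A$ cover $(1-o(1))d^2$ pairs $(s,\rho(s))$, and a member equivalent to an earlier one adds only $o(d)$ new pairs. Hence $A$ meets $(1-o(1))d$ classes. On the other hand, take one representative from each class of $W$. By averaging, there is a point $s$ with two properties: the points $\rho_j(s)$ take $(1-o(1))d$ values, and almost every representative $\alpha$ satisfies $\alpha\rho_j(s)=\rho_j\alpha(s)$ for all but $\sqrt\eta\,d$ indices $j$. If two such representatives agreed at $s$, they would agree at $(1-o(1))d$ points. So they take distinct values at $s$, and there are at most $(1+o(1))d$ classes.

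Let $\alpha$ be a product of at most four members of $A$. Both $\alpha A$ and $A$ meet more than half of the classes. So $\alpha\rho\sim\rho'$ for some $\rho,\rho'\in A$, and thus $\alpha\sim\rho'\rho$. It follows that the classes of the products of two members of $A$ form a group $\Gamma$ under composition, which contains every class that meets $A$. Hence $|\Gamma|=(1+o(1))d$, and the set $I=\{g\in\Gamma:g^2=1\}$ has more than $3|\Gamma|/4$ elements.

Each $g\in I$ commutes with every element of $I\cap gI$, which is more than half of $\Gamma$. So $I$ lies in the center, and $\Gamma$ is abelian. Then $I$ is a subgroup, so $I=\Gamma$ and $|\Gamma|$ is a power of 2.
\end{proof}

\section{The non-degenerate case}\label{five}

We use two known results. By a theorem of Faudree and Simonovits \cite{fasi}, the union of three internally disjoint 4-paths with the same ends has Tur\'an number $O(n^{5/4})$. The graph $J-y$ is obtained from it by attaching pendant paths, so $\ex(n,J-y)=O(n^{5/4})$.

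The other result is \cite[Corollary 4.3]{ger}, which gives the following for $J^+$. If $G$ is extremal for $\ex_r(n,J^+)$, then there are a partition $V(G)=V_1\cup V_2$ and a set $B$ of $O(1)$ vertices such that the graphs $G_i=G[V_i\setminus B]$ are $J$-free, and each vertex of $G_i$ has $o(n)$ neighbors in $V_i$ and $o(n)$ non-neighbors in $V_{3-i}$.

\begin{proof}[Proof of Corollary \ref{nondeg}]
Let $M\subset(0,1)$ be the finite set of points at which $\lambda(1-\lambda)^r+(1-\lambda)\lambda^r$ attains its maximum $\mu$ on $[0,1]$. A complete bipartite graph is extremal for $\ex_r(n,K_3)$ \cite{cy}, so $\ex_r(n,K_3)=\mu n^{r+1}+O(n^r)$. Let
\[\Delta(n)=\frac{\ex_r(n,J^+)-\ex_r(n,K_3)}{n^{r+1/3}},\qquad L=\max_{\lambda\in M}r(1-\lambda)^{r-1}\lambda^{4/3}.\]

For the lower bound, take a $\lambda\in M$ attaining $L$, and a complete bipartite graph with a part of order $\lambda n+O(1)$. Into that part put the largest graph that fits among those constructed for \textbf{(ii)} of Theorem \ref{powers}. The result is $J^+$-free, because deleting an independent set from $J^+$ leaves a copy of $J$ or of $C_4$. Each added edge increases $e_r$ by $(2r+o(1))((1-\lambda)n)^{r-1}$. Hence $\liminf\Delta(n)>0$ and $\limsup\Delta(n)\ge L$.

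Now let $G$ be extremal. By the structure described above and Lemma \ref{trunc},
\[e_r(G)\le e_r(K_{|V_1|,|V_2|})+2r|V_2|^{r-1}|E(G_1)|+2r|V_1|^{r-1}|E(G_2)|+o(n^{r+1/3}).\]
In particular, $|V_1|/n$ and $|V_2|/n$ are within $o(1)$ of $M$. Suppose that $G_1$ contains a 2-path. Then the common neighborhood of its three vertices in $G_2$ contains no $J-y$, since the middle vertex could play the role of $y$ and the two ends would complete $J^+$. By \eqref{top}, the other $o(n)$ vertices of $G_2$ meet $o(n^{4/3})$ of its edges, so $|E(G_2)|=o(n^{4/3})$. If $G_1$ contains no 2-path, it has at most $n$ edges. By symmetry we may therefore assume that $|E(G_2)|=o(n^{4/3})$.

As $|E(G_1)|\le\ex(|V_1|,J)$, \textbf{(i)} of Theorem \ref{powers} gives $\limsup\Delta(n)\le L$. Since $M$ is finite, there is an $\varepsilon>0$ such that for infinitely many $n$, all the numbers $\log_8(\lambda n)$ with $\lambda\in M$ have distance at least $2\varepsilon$ from the integers. For these $n$, \textbf{(iii)} of Theorem \ref{powers} gives $\Delta(n)\le(1-\delta)L+o(1)$.
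\end{proof}

\end{document}
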